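\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{{\rm sym}}

\begin{document}
\title{\bf Cardy's formula along the critical curve\\ for AB and enhanced percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider site percolation on the triangular lattice, modified at a small rate $s$ by an arbitrary local rule with threefold symmetry. The rule need not be monotone, planar or self-dual, and it may move the threshold. We show that at a suitable density $p(s)$ the crossing probabilities have the same scaling limit as in the unmodified critical model. In particular they obey Cardy's formula. This applies to critical AB percolation with the A-particles on the lattice and a dense Poisson process of B-particles, where we also obtain the one-arm exponent $5/48$.
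\end{abstract}

\section{Introduction and statement of results}

In AB percolation there are two species of particle, and links form only between nearby particles of different species \cite{IY}. Each species has its own density, so the threshold is a curve. Dereudre and Penrose \cite{DP} treated a large but finite density of B-particles as a weak local diminishment of a one-species model. They showed by the enhancement method \cite{AG,BBR} that it moves the threshold. That method does not describe the model on the new critical curve. The universality hypothesis \cite{LPS} predicts that, on large scales, nothing changes along the curve. We prove this for all weak symmetric perturbations of site percolation on the triangular lattice.

Let $\T\subset\mathbb{C}$ be the triangular lattice with unit edges. Let $H_r(x)$ be the hexagon of sites within graph distance $r$ of $x$, and set $H_r:=H_r(0)$. Each site carries a {\em label}. This consists of a colour, open or closed, and a mark from a finite set containing $0$. A {\em symmetric local perturbation} is given by an integer $b\ge1$, a rule turning the labels into a graph on $\T$, and laws $(\kappa_s)_{0\le s\le1}$ for the marks, with the following properties.
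\begin{itemize}
\item[i)] Edges have length at most $b$, and the edges at $x$ are determined by the labels in $H_b(x)$.
\item[ii)] If all marks in $H_b(x)$ are $0$, then $xy$ is an edge if and only if $x$ and $y$ are open neighbours.
\item[iii)] The rule commutes with translations and with the rotation by $2\pi/3$ about $0$. The rotation may permute the non-zero marks, and it preserves each $\kappa_s$.
\item[iv)] The map $s\mapsto\kappa_s$ is $C^1$, and $\kappa_0$ is the unit mass at $0$.
\end{itemize}
Under $\P_{p,s}$ all colours and marks are independent, sites are open with probability $p$, and marks have law $\kappa_s$. Examples include every enhancement or diminishment in the sense of \cite{AG} that has this symmetry, the deletion of bonds, and the addition of next-nearest-neighbour bonds.

A {\em quad} is a closed Jordan domain with two disjoint distinguished boundary arcs. Scale the graph by $\delta$ and draw its edges as segments. The quad is {\em crossed} if some path of the graph has a piece running inside the quad from one arc to the other. Under $\P_{1/2,0}$, crossing probabilities converge as $\delta\downarrow0$ to conformally invariant limits, given for a single quad by Cardy's formula \cite{Smi,CN06}.

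\begin{theo}\label{main}
For every symmetric local perturbation there exist $s_0>0$ and a $C^1$ function $p:[0,s_0]\to(0,1)$, with $p(0)=1/2$, such that for all $s\le s_0$ and all quads $Q_1,\dots,Q_j$,
$$
\lim_{\delta\downarrow0}\P_{p(s),s}[Q_1,\dots,Q_j\mbox{ are crossed}]
=\lim_{\delta\downarrow0}\P_{1/2,0}[Q_1,\dots,Q_j\mbox{ are crossed}].
$$
In particular, Cardy's formula holds under $\P_{p(s),s}$.
\end{theo}

For the AB model, place an A-particle at each site of $\T$ with probability $p$. Let the B-particles form an independent Poisson process of intensity $\mu$ in the plane. Link particles of different species within distance $\rho$, where $1/2<\rho<1/\sqrt3$, and regard two A-particles as adjacent if they are linked to a common B-particle. Let $p_c(\mu)$ be the threshold in $p$.

\begin{theo}\label{ab}
For all sufficiently large $\mu$, the function $p_c$ is $C^1$, and at $p=p_c(\mu)$ the conclusion of Theorem \ref{main} holds. Moreover, the origin is then joined to distance $n$ with probability $n^{-5/48+o(1)}$.
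\end{theo}

This model is mixed site--bond percolation with bond density close to $1$. No formula for its critical curve is known.

Cardy's formula has been transferred from $\T$ to some modifications which leave large clusters essentially unchanged \cite{CNS}, including inessential enhancements \cite{Cam}. It has also been proved for a family with an exact colour-switching identity \cite{CL}, and announced for Voronoi percolation \cite{OA}, which is self-dual. The universality results of \cite{DKKMO} rest on the star--triangle relation. As far as we know, Theorem \ref{main} is the first result covering a class of percolation models with no such structure. For the Ising model, perturbative universality is known by fermionic methods \cite{GGM}. We do not treat large $s$, or Poisson A-particles. Without the rotation symmetry one expects a linear image of the limit, and we do not treat that case either.

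Our strategy is to differentiate crossing probabilities along the curve $(p(s),s)$, as proposed in a related setting by Beffara \cite{Bef}. At scale $R$ there are about $R^2$ sites, each with influence about $R^{-5/4}$. So the effects of $p$ and $s$ have to cancel to relative order better than $R^{-3/4}$. The coupling of Garban, Pete and Schramm \cite{GPS} gives cancellation with an unspecified small exponent. We use SLE to show that the first correction has relative order $R^{-3/4}$ and spin two, so that the symmetry removes it. To transfer this estimate to the perturbed model, we show by induction on the scale that the perturbation can be switched off in an annulus with little effect on connections away from it.

\section{Proof of the theorems}Let $A\subset\T$ be finite. A site of $A$ is {\em peripheral} if it lies within distance $3b$ of $A^c$. An edge is {\em internal} if it has an endpoint at distance more than $2b$ from $A^c$. The {\em trace} of $A$ records the labels of the peripheral sites, and which pairs of them are joined by paths of internal edges. It is a function of the labels in $A$. All other edges can be decided without looking at non-peripheral sites of $A$. Hence, if $A_1,A_2\subset A$ are disjoint, the trace of $A$ is a function of the traces of $A_1,A_2$ and of the labels in $A\setminus(A_1\cup A_2)$.

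For independent labels and $r<R$, the trace of $H_R$ is therefore obtained from that of $H_r$ by a Markov kernel $T[r,R]$. We let it act on signed measures $\nu$ of total mass zero, with the norm $\|\nu\|=\sum_\tau|\nu(\tau)|$. It is a contraction. We write $T^u$ when all sites have parameter $u=(p,s)$, and $T^0$ when $u=u_0:=(1/2,0)$. These kernels preserve the {\em symmetric} measures, meaning those invariant under the rotation by $2\pi/3$. The operator norm on this subspace is denoted $\|\cdot\|_\sym$.

The following estimate for the unperturbed model is proved in Section \ref{seclin}.

\begin{lemm}\label{linear}
If $M$ is a sufficiently large power of two, then for all sufficiently large $r$,
\begin{equation}\label{lina}
M^{-1.2501}\le\|T^0[r,Mr]\|_\sym\le\|T^0[r,Mr]\|\le M^{-1.2499},
\end{equation}
and there exist a symmetric measure $v$ of mass zero and a linear functional $\ell$ with
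\begin{equation}\label{linb}
\|T^0[r,Mr]-v\otimes\ell\|_\sym\le M^{-2.035}.
\end{equation}
\end{lemm}

Fix a large power of two $K$, then a large even $r_0$. Set $r_k:=r_0K^k$ and $\vartheta:=K^{-2.02}$, and define
$$
T^u_k:=T^u[r_k,r_{k+1}],\quad
\tilde T^u_k:=T^u[r_{k+1}/2,r_{k+1}]\,T^0[2r_k,r_{k+1}/2]\,T^u[r_k,2r_k].
$$
Let $U_n$ be the set of parameters $u$ such that, for all $k\le n$,
\begin{equation}\label{good}
\|T^u_k-\tilde T^u_k\|<K^{-3}\quad\mbox{and}\quad\|T^u_{k+1}T^u_k\|_\sym>K^{-2.502}.
\end{equation}
This set is relatively open, and it contains $u_0$ by (\ref{lina}).

Under $\P_u$, differentiate the law of the trace of $H_{r_k}$ with respect to the parameters $p$ and $s$ of the origin alone. This gives symmetric measures $\nu_k^p$ and $\nu_k^s$ of mass zero, which $T_k^u$ maps to $\nu^p_{k+1}$ and $\nu^s_{k+1}$. At $u_0$, the norm of $\nu^p_k$ is at least the probability that $0$ is pivotal for joining two opposite sides of $H_{r_k}$. This probability is $r_k^{-5/4+o(1)}$ \cite{Kes,SW}. Thus $\|\nu^p_{k+1}\|>\vartheta\|\nu^p_k\|$ for some $k$, and by increasing $r_0$ we may take $k=0$. Fix a neighbourhood $W$ of $u_0$ and $c>0$ such that
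\begin{equation}\label{start}
\|\nu^p_1\|\ge\vartheta\|\nu^p_0\|+c\quad\mbox{on }W.
\end{equation}
In this section constants may depend on $K$, $r_0$ and the perturbation, but not on $n$ or $k$.

\begin{lemm}\label{tangent}
There is a continuous function $\lambda_n$ on $U_n\cap W$ such that $|\lambda_n|\le C$ and
\begin{equation}\label{decay}
\|\nu^s_k+\lambda_n\nu^p_k\|\le Cr_k^{-2.02},\qquad k\le n.
\end{equation}
Moreover $|\lambda_n-\lambda_k|\le CK^{-0.76k}$ on $U_n\cap W$, for $k\le n$.
\end{lemm}

\begin{proof}
The argument is a form of the avalanche principle \cite{GS}. Drop the superscript $u$. By Lemma \ref{linear} and (\ref{good}), for $k\le n$ we have, on symmetric measures,
$$
\|T_k\|\le2K^{-1.249},\qquad T_k=v_k\otimes\ell_k+E_k,\qquad\|E_k\|\le2K^{-2.03}.
$$
Here $v_k\otimes\ell_k$ comes from inserting (\ref{linb}) in $\tilde T_k$, so it is continuous in $u$. It is non-zero by (\ref{good}). Normalise $\|v_k\|=1$. Then $\|\ell_k\|\le3K^{-1.249}$, and (\ref{good}) gives $\|T_{k+1}v_k\|\ge K^{-1.253}/4$ for $k<n$.

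Call a symmetric measure $\nu$ {\em slow} at step $k$ if $\|T_k\nu\|>\vartheta\|\nu\|$. In that case $\|E_k\nu\|\le2K^{-0.01}\|T_k\nu\|$, so $|\ell_k(\nu)|\ge\|T_k\nu\|/2>0$. If also $k<n$, then
$$
\|T_{k+1}T_k\nu\|\ge\left(\tfrac18K^{-1.253}-4K^{-1.259}\right)\|T_k\nu\|\ge K^{-1.26}\|T_k\nu\|.
$$
So slowness passes from each step to the next. By (\ref{start}), $\nu^p_k$ is slow for all $k\le n$, and $\|\nu^p_k\|\ge c'K^{-1.26k}$.

Set $\lambda_n:=-\ell_n(\nu^s_n)/\ell_n(\nu^p_n)$. The measure $\nu^s_k+\lambda_n\nu^p_k$ is not slow for $k=n$, hence not for any $k\le n$. For $k=0$ this and (\ref{start}) bound $\lambda_n$, and (\ref{decay}) follows. Finally, subtracting (\ref{decay}) for $\lambda_n$ and for $\lambda_k$ gives $|\lambda_n-\lambda_k|\,\|\nu_k^p\|\le C\vartheta^k$.
\end{proof}

By Peano's theorem there is a maximal curve $\gamma_n(t)=(p_n(t),t)$ in $U_n\cap W$ with $p_n(0)=1/2$ and $p_n'=\lambda_n\circ\gamma_n$. An {\em environment} is a function $e:\T\to[0,s]$. Under it the labels are independent, and site $x$ has parameter $\gamma_n(e(x))$. A family of lattice lines {\em carries} $e$ if $e(x)=e(y)$ for all neighbours $x,y$ lying on none of the lines.

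\begin{lemm}\label{compare}
There exist $s_0>0$ and constants $C_N$ such that every $\gamma_n$ is defined on $[0,s_0]$, and the following holds for $s\le s_0$, $k\le n$ and $N\ge1$. Let $e,e'$ be carried by the same family of at most $N$ lines, parallel ones being at least $r_k/N$ apart. Suppose they differ only on a set $Z$ of diameter at most $Nr_k$, and let $A$ contain the $(r_k/N)$-neighbourhood of $Z$. Then the laws of the trace of $A$ under $e$ and $e'$ differ in norm by at most $C_Ns\,r_k^{-0.01}$.
\end{lemm}

\begin{proof}
Let $s\le s_0$ be in the domain of $\gamma_n$, with $s_0$ to be chosen. We prove the bound by induction on $k$, together with the following statement.
\begin{itemize}
\item[(B$_k$)] If an environment is carried, within $H_{r_{k+1}}$, by pairwise non-parallel lines which all meet $H_{r_k}$, then $\|T[r_k,r_{k+1}]\|\le K^{-1.01}$.
\end{itemize}

Assume (B$_j$) for all $j<k$. If $r_k\le2Nr_0$, the bound follows by changing the sites of $Z$ one at a time. Otherwise let $k'$ be the largest index with $2r_{k'}<r_k/N$. Put $e_t:=(1-t)e+te'$. The $t$-derivative of the law of the labels is a sum over $x\in Z$. The term for $x$ is $e'(x)-e(x)$ times the signed product measure in which the law at $x$ is differentiated along $\gamma_n$. We follow the images of this signed measure under the traces of $H_{r_j}(x)$, for $j=0,\dots,k'$.

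Let $d$ be the distance from $x$ to the lines, truncated to lie in $[1,r_{k'}]$. As long as $r_j<d$, the environment is constant on $H_{r_j}(x)$ and (\ref{decay}) applies. At most one line in each of the three directions meets $H_{r_{k'}}(x)$. So (B$_j$) applies to all but at most three of the remaining steps. The final image therefore has norm at most
$$
Cd^{-2.02}(d/r_{k'})^{1.01}.
$$
Passing to the trace of $A$ does not increase the norm. There are $O(N^2r_k)$ sites of $Z$ for each $d<r_{k'}$, and $O(N^2r_k^2)$ with $d=r_{k'}$. Summing gives the asserted bound, with $C_N$ independent of $s_0$.

Next, take $N_0:=2K^2+15$ and require $C_{N_0}s_0\le K^{-3}/2$. Given $e$ as in (B$_k$), let $e'$ be $0$ on $Z:=H_{r_{k+1}/2}\setminus H_{2r_k}$ and equal to $e$ elsewhere. The kernel $T[r_k,r_{k+1}]$ is obtained by gluing on the trace of $A:=H_{r_{k+1}}\setminus H_{r_k}$. By the bound just proved, the kernels for $e$ and $e'$ differ by at most $K^{-3}/2$. The latter has norm at most $K^{-1.249}$ by (\ref{lina}). This proves (B$_k$) and completes the induction.

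It remains to extend the curve. The case $e\equiv s$ above gives the first condition of (\ref{good}) at $u=\gamma_n(s)$, with a factor $2$ to spare. Now compare $e\equiv0$ with the environment equal to $s$ on $H_{r_{k+2}}\setminus H_{r_k}$ and to $0$ elsewhere, taking $A:=H_{2r_{k+2}}\setminus H_{r_k/2}$. This gives
$$
\|T^u_{k+1}T^u_k\|_\sym\ge\|T^0[r_k/2,2r_{k+2}]\|_\sym-K^{-3}\ge K^{-2.501}-K^{-3}.
$$
Also $|p_n(s)-1/2|\le Cs_0$. So, for $s_0$ small, the curve stays in a compact subset of $U_n\cap W$ up to time $s_0$, and cannot terminate before then.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A subsequence of $(p_n)$ converges uniformly on $[0,s_0]$ to a function $p$. The curves $\gamma_n$, $n\ge k$, lie in a fixed compact subset of $U_k\cap W$. By the last part of Lemma \ref{tangent} the derivatives also converge uniformly, so $p$ is $C^1$. The bound of Lemma \ref{compare} passes to the limit, and then holds for every $k$ with the curve $\gamma(t):=(p(t),t)$.

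Fix $s\le s_0$. By a {\em polygon} we mean a bounded region whose boundary consists of finitely many segments in the lattice directions. For a polygon $D$, let $\P^D$ be the law at mesh $\delta$ with parameter $\gamma(s)$ in $D$ and $u_0$ outside. Let $E$ be an event defined by the crossings of finitely many quads or annuli, and let $\Gamma$ be the union of their boundaries. If $A$ is at positive distance from $\Gamma$ and $\delta$ is small, then $E$ depends on the labels in $A$ only through their trace. So Lemma \ref{compare} gives
\begin{equation}\label{swap}
\P^D[E]-\P^{D'}[E]\to0\quad\mbox{as }\delta\downarrow0,\quad\mbox{if }{\rm dist}(D\triangle D',\Gamma)>0.
\end{equation}

Apply this first to the event that a path joins the circles of radii $\eps$ and $a$ about a point $z$. Let $D'$ be $D$ minus a hexagonal annulus lying between these circles. In that annulus the model is unperturbed, so the Russo--Seymour--Welsh (RSW) estimates give
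\begin{equation}\label{onearm}
\lim_{\eps\downarrow0}\,\sup_D\,\limsup_{\delta\downarrow0}\P^D[\mbox{a path joins the two circles}]=0.
\end{equation}

The limiting probabilities under $\P_{u_0}$ are continuous in the quads \cite[Lemma 5.1]{SS}. By monotonicity we may therefore assume that the $Q_i$ have piecewise linear boundaries. Let $E$ be the event that they are all crossed. Choose slightly shorter and wider piecewise linear quads $Q_i'$, so that the corresponding event $E'$ contains $E$. We may arrange that the union $\Gamma'$ of their boundaries meets $\Gamma$ in a finite set.

Let $D$ be a polygonal neighbourhood of $\Gamma$. Obtain $D'$ from it by removing a hexagon of radius $\eps$ about each point of $\Gamma\cap\Gamma'$. Given $\eps$, we take $D$ so thin that $D'$ is at positive distance from $\Gamma'$. By (\ref{swap}),
$$
\P_{\gamma(s)}[E]=\P^D[E]+o(1)\le\P^D[E']+o(1),\qquad\P^{D'}[E']=\P_{u_0}[E']+o(1).
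$$
Couple $\P^D$ and $\P^{D'}$ to agree outside the small hexagons. If $E'$ occurs in only one of the two configurations, then in that one some crossing passes within $2\eps$ of $\Gamma\cap\Gamma'$. By (\ref{onearm}), this has vanishing probability as $\delta\downarrow0$ and then $\eps\downarrow0$. Hence
$$
\limsup_{\delta\downarrow0}\P_{\gamma(s)}[E]\le\lim_{\delta\downarrow0}\P_{u_0}[E'].
$$
Let $Q_i'$ tend to $Q_i$. The same argument with longer and narrower quads gives the matching lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ab}]
Only neighbouring sites can share a B-particle, and the lenses in which they can do so are disjoint. So each bond is deleted independently with probability $s=e^{-\mu a}$, where $a$ is the area of a lens. Let the mark at $x$ list the deleted bonds among those from $x$ to $x+e^{2\pi ik/3}$, $k=0,1,2$. This is a symmetric local perturbation.

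The proof of Theorem \ref{main} applies equally to crossings of annuli. So at $(p(s),s)$ the probability of crossing a large annulus of ratio $L$ converges to the unperturbed limit, which is $L^{-5/48+o(1)}$ \cite{LSW02}. Independence in disjoint annuli bounds the one-arm probability above by $n^{-5/48+o(1)}$. For the lower bound, join crossings of overlapping annuli by open circuits. The model is planar and satisfies Harris' inequality, so by Theorem \ref{main} each circuit costs a constant factor independent of $L$.

In particular $p(s)\le p_c$. Suppose $p(s)<p_c$ for some $s<s_0$. By monotonicity and the continuity of $p$, for $s'$ slightly larger than $s$ the point $(p(s'),s')$ is interior to the non-percolating region. There connection probabilities decay exponentially \cite{MMS}, which contradicts Theorem \ref{main}. So $p_c(\mu)=p(e^{-\mu a})$.
\end{proof}

\section{Proof of the four-arm estimate}\label{seclin}

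We now prove Lemma \ref{linear}. Throughout, the model is critical site percolation, and sites are viewed as hexagonal cells. We use the following known facts.
\begin{itemize}
\item[(F1)] The collection of interfaces has a scaling limit, whose law in a Jordan domain of the Riemann sphere is invariant under conformal and anticonformal maps \cite{Smi,CN06,GMQ}. In piecewise analytic domains, crossing and arm events are determined by the limit. Their probabilities converge, and the convergence is stable under small deformations of the domain \cite{SS}, \cite[Section 2]{GPS}.
\item[(F2)] The exploration path in a disc converges to chordal SLE$_6$ \cite{Smi,CN07}. Until it separates its target from $0$, this is a time-changed radial SLE$_6$ \cite{LSW01}.
\item[(F3)] In the limit, four and six alternating arms cross an annulus of ratio $L$ with probabilities $L^{-5/4+o(1)}$ and $L^{-35/12+o(1)}$ \cite{SW}. Two and three disjoint arms of any colours cross a half-annulus with probabilities $O(L^{-1})$ and $O(L^{-2})$. The probability that $H_r$ is pivotal for joining opposite sides of $H_R$, $R\ge2r$, is comparable to the four-arm probability \cite{Kes,Nol}.
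\end{itemize}
The invariance in (F1) extends to a conformal map between two doubly connected domains with analytic boundaries. Indeed, use the map to glue the first domain with its hole to the second domain with its exterior, and uniformise the resulting sphere. This writes the map as a composition of two conformal maps of Jordan domains.

A {\em marked annulus} is a bounded doubly connected domain $\Omega$ with four marked points on each boundary component, the arcs between them being alternately open and closed. Open paths in $\Omega$ generate an equivalence relation on the four open arcs. Let $\cE(\Omega)$ be the event that it has two classes, each made of one inner and one outer arc. Equivalently, all four interfaces from the outer marked points end at inner marked points.

Map $\Omega$ conformally onto $\{e^{-m}<|z|<1\}$, which we also view as a flat cylinder of length $m$. The arguments of the inner and outer marked points form vectors $\alpha,\theta$ in
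$$
\cS:=\{\theta\in\R^4:\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi\},
$$
numbered so that the first arc is open. We call $(m,\alpha,\theta)$ the {\em data} of $\Omega$. Let $F(m,\alpha,\theta)$ be the limiting probability of $\cE$ in the round annulus. By (F1) it is symmetric in $\alpha$ and $\theta$.

All functions on $\cS$ below are invariant under the relabelling $\theta\mapsto(\theta_3,\theta_4,\theta_1+2\pi,\theta_2+2\pi)$. The {\em gaps} of $\theta$ are the lengths of its four arcs. Put
$$
\bar\theta:=\frac14\sum_i\theta_i,\qquad
G(\theta):=\prod_{i<j}\sin^{1/3}\frac{\theta_j-\theta_i}2,\qquad
w(\theta):=(\mbox{least gap})^{-4/5}.
$$
Two sets of data are {\em $\eps$-close} if their values of $m$, their corresponding angles, and the logarithms of their corresponding gaps all differ by at most $\eps$. In this section constants are absolute.

\begin{lemm}\label{holder}
If $m\ge10$, $\eps\le1$, and $(m',\alpha',\theta')$ is $\eps$-close to $(m,\alpha,\theta)$, then
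$$
|F(m',\alpha',\theta')-F(m,\alpha,\theta)|\le C\eps^{4/5}(w(\alpha)+w(\theta))e^{-1.24m}.
$$
\end{lemm}

\begin{proof}
Define both events on one configuration. Each requires four arms across the part of the cylinder at distance more than $3$ from its ends, which has probability $O(e^{-1.24m})$. Let $u$ be the least of the eight gaps. If $\eps/u$ is not small, this already proves the bound.

Otherwise, suppose that exactly one event occurs. Then two open arcs are joined by an open path in one annulus but not in the other. Lift this path to the universal cover, truncated far away to a rectangle. By duality, in the cover of the other annulus a closed path separates the corresponding lifts of the two arcs. The two paths are disjoint, but they would have to cross if their ends were suitably extended by segments of length $O(\eps)$. So an endpoint $z$ of one of them lies within $O(\eps)$ of the other.

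Let $d$ be the distance from $z$ to the marked points, truncated to $[\eps,1]$. The other three endpoints are at distance at least $d-O(\eps)$ from $z$, and both paths have diameter at least a constant times $u$. Thus near $z$ there are three half-plane arms from scale $\eps$ to scale $d$, and two from scale $d$ to scale $u$ if $d<u$. Sum over boundary intervals of length $\eps$. By (F3), the probability is at most
$$
C\sum_{k\ge1}k^{-2}\min(1,k\eps/u)\le C(\eps/u)^{4/5}.
$$
These events are independent of the four arms in the middle.
\end{proof}

Next we need convergence without any regularity of the boundary.

\begin{lemm}\label{rough}
Let $\Omega_n$ be marked annuli made of cells whose mesh tends to $0$. Suppose they are uniformly bounded, their holes contain a fixed disc, and their data satisfy $m_n\ge20$. Then $\P[\cE(\Omega_n)]-F(m_n,\alpha_n,\theta_n)\to0$.
\end{lemm}

\begin{proof}
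Pass to a subsequence along which the data converge and the maps from the cylinders onto $\Omega_n$ converge locally uniformly to a conformal map. We use cylinder coordinates. For fixed $a>0$, uniformly in the boundary point $z$,
\begin{equation}\label{bdry}
\lim_{\eps\downarrow0}\limsup_n\P[\mbox{a cluster of diameter}\ge a\mbox{ comes within $\eps$ of }z]=0,
\end{equation}
for clusters of either colour. Indeed, by the length--area method some semicircle about $z$ of radius in $(\eps,\sqrt\eps)$ has an image in $\Omega_n$ of Euclidean length $O(|\log\eps|^{-1/2})$. The cluster meets this image, and by Beurling's estimate it has Euclidean diameter bounded below. So (\ref{bdry}) follows from RSW. If a gap tends to $0$, this shows that both terms in the lemma tend to $0$. We now assume that the gaps stay above $4a$.

Let $\Omega_n^\eps$ be the cylinder shortened by $\eps$ at both ends, with the same angles. By (F1) and Lemma \ref{holder}, it suffices to show that the same pairs of open arcs are joined in $\Omega_n$ and in $\Omega^\eps_n$, with probability close to $1$ for $\eps$ small and $n$ large.

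By (\ref{bdry}), fix $h$ so that, with probability close to $1$, no cluster of diameter $a$ comes within $2h$ of a marked point. Let $I$ be one of the eight arcs, and measure heights from $I$. As in \cite{Kes}, consider the successive leftmost disjoint open vertical crossings of $I\times[\eps,h]$. Their number is tight uniformly in $\eps$, by RSW and the BK inequality, and every open vertical crossing meets one of them.

Given one of them, with lower end $z$, the cells to its right and those below height $\eps$ are unexamined. By (\ref{bdry}), they are unlikely to contain a closed path from within $2\eps$ of $z$ to distance $h/2$. If there is no such path, then by duality the crossing is joined to the boundary within distance $h/2$ of $z$. The same holds with the colours exchanged. So, with probability close to $1$, every monochromatic path of diameter at least $a$ in $\Omega_n^\eps$ which starts on $I\times\{\eps\}$ and leaves $I\times[\eps,h]$ can be prolonged to $I$ inside $I\times[0,h]$.

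On this event, open connections between arcs of $\Omega_n^\eps$ persist in $\Omega_n$. Conversely, suppose two arcs are not joined in $\Omega_n^\eps$. In any long rectangle of the cover, any two of their lifts are separated by a closed path. Its prolongation separates them in the cover of $\Omega_n$. So they are not joined in $\Omega_n$ either.
\end{proof}

Write a marked annulus as $V\setminus J$, where $V$ is simply connected and $J\ni0$ is the hole. Let $f_V$ map $V$ onto the unit disc, with $f_V(z)\sim z/R_V$ at $0$. Let $f_J$ map the exterior of $J$ onto that of the unit disc, with $f_J(z)\sim z/R_J$ at $\infty$. Here $R_V,R_J>0$. Let $\theta_V$ and $\alpha_J$ be the arguments of the images of the marked points under these maps.

\begin{lemm}\label{distort}
If $q:=R_J/R_V$ is small, then the data of $V\setminus J$, suitably rotated, are $Cq$-close to $(\log(1/q),\alpha_J,\theta_V)$.
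\end{lemm}

\begin{proof}
Let $\phi$ be the map onto the round annulus, and set $\psi(z):=R_Jf_V(z)f_J(z)/z$. By Koebe's estimates, $\log|\psi|$ is $O(q)$ on the outer boundary and $\log q+O(q)$ on the inner one. The function $\log(\phi/\psi)$ is single-valued, so its real part has the same mean on all circles of the cylinder. Comparing the two ends gives $m=\log(1/q)+O(q)$. By the maximum principle the real part is then $O(q)$ everywhere.

Expand in a Laurent series and rotate $\phi$ to make the constant term real. We obtain $\log(\phi/\psi)=O(q)$ at distance at least $1$ from the ends. On $\{|\phi|=e^{-1}\}$ we also have $\psi/f_V=1+O(q)$, so $\log(\phi/f_V)=O(q)$ there. This function is imaginary on the outer circle. By reflection and Cauchy's estimate, it and its derivative are $O(q)$ on that circle. This controls the outer angles and gaps. For the inner ones use $\log(e^m\phi/f_J)$.
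\end{proof}

Let $c_i:=\sum_{j\ne i}\cot((\theta_i-\theta_j)/2)$, and let $P_t$ be the semigroup of the diffusion on $\cS$ with generator
$$
{\cal L}:=\sum_{i=1}^4(3\partial_i^2+c_i\partial_i),
$$
killed when a gap vanishes. It describes four interfaces growing at equal rates; this link with Dyson's Brownian motion goes back to Cardy \cite{Car}, see also \cite{HL}. Let $Y_0$ be the span of $G$, and $Y_1$ the span of $G\cos2\bar\theta$ and $G\sin2\bar\theta$.

\begin{lemm}\label{dyson}
The operator $P_t$ acts as $e^{-5t}$ on $Y_0$ and as $e^{-8t}$ on $Y_1$. There are projections $\Pi_0,\Pi_1$ onto these spaces such that, for $t\ge1$ and $|f|\le w$,
$$
\|\Pi_0f\|_\infty+\|\Pi_1f\|_\infty\le C,\qquad
\|P_tf-e^{-5t}\Pi_0f-e^{-8t}\Pi_1f\|_\infty\le Ce^{-9t}.
$$
In particular $P_tw\le C$ for $t\ge1$.
\end{lemm}

\begin{proof}
We have $\partial_i\log G=c_i/6$, and
$$
\sum_ic_i^2=\sum_{i\ne j}\sin^{-2}\frac{\theta_i-\theta_j}2-20.
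$$
Hence ${\cal L}G=-5G$. By Girsanov's theorem $P_tf=e^{-5t}G\tilde P_t(f/G)$, where $\tilde P_t$ is the semigroup of $d\theta_i=\sqrt6\,dB_i+2c_i\,dt$. This is the circular Dyson motion with parameter $\beta=4/3$, which has no collisions \cite{CeL}. Its centre $\bar\theta$ is a Brownian motion of variance $3t/2$, independent of the gaps. The gaps have stationary density proportional to $G^4$.

Run two copies with the same noise from points $x,y$ with $\bar x=\bar y$. Since $\cot'\le-1$,
$$
\sum_i2(c_i(x)-c_i(y))(x_i-y_i)\le-\sum_{i<j}(x_i-y_i-x_j+y_j)^2=-4|x-y|^2.
$$
So their distance at time $t-1$ is at most $\xi:=e^{-4(t-1)}|x-y|$. Following \cite{ATW}, give the second copy an extra drift of size $\xi$ towards the first, from time $t-1$ until they meet. They meet by time $t$, and the Girsanov density is $1+O(\xi)$ in $L^2$. Therefore
$$
|\tilde P_th(y)-\tilde P_th(x)|\le Ce^{-4t}\,(\tilde P_t(h^2)(x))^{1/2}.
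$$

Take $h=f/G$, and average over $x$ with stationary gaps and centre $\bar y$. The right side averages to $O(e^{-4t})$, because $h^2G^4\le C(\mbox{least gap})^{-14/15}$ is integrable. Thus
$$
\tilde P_th(y)=\E\,\hat h(\bar y+\sqrt{3/2}\,B_t)+O(e^{-4t}),
$$
where $\hat h(c)$ is the stationary average of $h$ at centre $c$. The function $\hat h$ is bounded, and it has period $\pi$ by the invariance under relabelling. Its Fourier modes $e^{ikc}$ decay at rates $3k^2/4=0,3,12,\dots$. The modes $k=0$ and $k=\pm2$ define $\Pi_0$ and $\Pi_1$.
\end{proof}

\begin{lemm}\label{expand}
There exist a constant $c_0$ and a function $S\in Y_1\otimes Y_1$ such that, uniformly in $\alpha,\theta$ as $m\to\infty$,
$$
F(m,\alpha,\theta)=c_0e^{-5m/4}G(\alpha)G(\theta)+e^{-2m}S(\alpha,\theta)+O(e^{-2.04m}).
$$
\end{lemm}

\begin{proof}
Let $F_+(m,\alpha,\theta)$ and $F_-(m,\alpha,\theta)$ be the supremum and infimum of $F$ over data that are $C_1e^{-m}$-close to $(m,\alpha,\theta)$, where $C_1$ is a large constant. We first show that, for $m$ large and $t\in[1,2]$,
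\begin{equation}\label{step}
P_tF_-(m,\alpha,\cdot)\le F(m+4t,\alpha,\cdot)\le P_tF_+(m,\alpha,\cdot).
\end{equation}

Consider a marked annulus consisting of the unit disc minus a very small hole around $0$. Explore the interface from the $i$th outer marked point. Stop when the logarithm of the conformal radius at $0$ has fallen by a prescribed bounded amount, or when an outer gap falls to a small value $u$. The conditional probability of $\cE$ is its probability in the remaining marked annulus. By (F2) and Lemma \ref{rough}, the value of $F$ is therefore the mean of its values after running radial SLE$_6$ from that point up to the corresponding time. In that evolution the logarithmic radius falls at rate $1$, and the angles have generator
$$
{\cal L}_i:=3\partial_i^2+\sum_{j\ne i}\cot\frac{\theta_j-\theta_i}2\,\partial_j.
$$
We may map the outer domain back to the disc and repeat.

Start from the round annulus with data $(m+4t,\alpha,\theta)$. Run the four curves in turn, each for time $t/N$, for $N$ rounds. If a gap falls to $u$ we stop; then $F$ is uniformly small as $u\downarrow0$, by Lemma \ref{distort} and RSW. Otherwise, by Lemma \ref{distort}, the final data are $C_1e^{-m}$-close to $(m,\alpha,\theta^N)$, where $\theta^N$ is the final vector of angles. Since $\sum_i{\cal L}_i={\cal L}$ and the coefficients are smooth while the gaps exceed $u$, the angle process converges to the ${\cal L}$-diffusion as $N\to\infty$. Letting $N\to\infty$ and then $u\downarrow0$ gives (\ref{step}).

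Fix $\alpha$ and put $f_m:=F(m,\alpha,\cdot)$. By (\ref{step}), Lemma \ref{holder} and the bound $P_tw\le C$,
\begin{equation}\label{rec}
\|f_{m+4t}-P_tf_m\|_\infty\le Cw(\alpha)e^{-2.04m},\qquad t\in[1,2].
\end{equation}
The projections in Lemma \ref{dyson} commute with $P_t$, by uniqueness of the expansion there. So (\ref{rec}) shows that $e^{5m/4}\Pi_0f_m$ and $e^{2m}\Pi_1f_m$ converge, with errors $O(w(\alpha)e^{-0.79m})$ and $O(w(\alpha)e^{-0.04m})$. Iterating (\ref{rec}) with $t=1$ bounds the rest of $f_m$ by
$$
Cw(\alpha)\sum_{k\ge0}e^{-9k}e^{-2.04(m-4k)}=O(w(\alpha)e^{-2.04m}).
$$
Hence $F=F_0+O(w(\alpha)e^{-2.04m})$, where $F_0=e^{-5m/4}S_0+e^{-2m}S$, with $S_0(\alpha,\cdot)\in Y_0$ and $S(\alpha,\cdot)\in Y_1$. Since $F$ is symmetric in $\alpha,\theta$, so are $S_0$ and $S$. Thus $F_0$ has the stated form, and the error is also $O(w(\theta)e^{-2.04m})$.

It remains to remove the weight. Passing to $\eps$-close data multiplies $G$ and $w$ by $1+O(\eps)$, and changes $F_0$ by $O(\eps e^{-5m/4})$. So $F_\pm=F_0+O(w(\theta)e^{-2.04m})$. Insert this in (\ref{step}) with $t=1$, and use $P_1F_0(m,\alpha,\cdot)=F_0(m+4,\alpha,\cdot)$ and $P_1w\le C$.
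\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Write $M=2^n$ and $R=Mr$. Glue two traces $\tau,\tau_0$ of $H_r$ to the same configuration in $H_R\setminus H_r$. The resulting traces of $H_R$ agree unless two distinct open clusters cross $H_{R/2}\setminus H_{2r}$. With (F3), this gives the upper bound in (\ref{lina}). For the lower bound, take the traces of the all-open and all-closed unmarked configurations, which are symmetric. Test their difference against the event that two opposite sides of $H_R$ are joined, and use (F3).

For (\ref{linb}), fix $\tau_0$ and let $\tau$ be arbitrary. Let $g$ be a rotation-invariant function of the trace of $H_R$, with $|g|\le1$. Let $\Delta$ be the difference of its values for $\tau$ and $\tau_0$. We explore from both sides, in the manner of the ``faces'' of \cite{GPS}.

Reveal the colours in $H_{2r}\setminus H_r$. For $i=1,2,\dots$, follow each interface leaving the boundary circuit of $H_{2r}$ until it returns to that circuit or reaches the boundary of $H_{2^{i+1}r}$. Stop at the first index $i=I$ for which at most four reach that boundary. Let $J$ consist of $H_{2r}$, the revealed cells and the cells they enclose, and reveal the latter too. Along the boundary of $J$, the colour changes exactly at the tips of the surviving interfaces.

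In the same way, reveal $H_R\setminus H_{R/2}$ and explore inwards to the radii $2^{-i-1}R$, stopping at an index $I'$. Let $V$ be the component of $0$ in the complement of the cells revealed by this second exploration, and reveal everything outside $V$. By the six-arm bound, for $r$ large and $i\le n-n_0$,
\begin{equation}\label{tails}
\P[I\ge i]+\P[I'\ge i]\le C2^{-2.9i}.
\end{equation}
Here $n_0$ is a large constant. On the event $B:=\{I+I'\le n-n_0\}$ the explorations use disjoint regions, and $\P[B^c]=O(n2^{-2.9n})$.

Suppose $B$ occurs. If $\partial J$ or $\partial V$ has fewer than four arcs, then $\Delta=0$. Otherwise $V\setminus J$ is a marked annulus of unexamined cells. The trace of $H_R$ is determined by the configuration outside $V$ and by whether the two open arcs of $\partial V$ are joined through $V$. Let $\zeta\in[-2,2]$ be the value of $g$ if they are, minus its value if they are not. Let $\sigma\in\{-1,0,1\}$ be the indicator that the two open arcs of $\partial J$ are joined through $J$ under $\tau$, minus the same indicator under $\tau_0$. Set $\sigma$ or $\zeta$ to $0$ when the corresponding boundary has fewer than four arcs. Then, on $B$,
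$$
\Delta=\sigma\,\zeta\,{\bf 1}_{\cE(V\setminus J)}.
$$

We have $q=R_J/R_V\le C2^{I+I'-n}$. By Lemmas \ref{rough}, \ref{distort} and \ref{expand}, the conditional probability of $\cE(V\setminus J)$ is
$$
c_0q^{5/4}G(\alpha_J)G(\theta_V)+q^2S(\alpha_J,\theta_V)+O(q^{2.04})+o(1),
$$
where the last term tends to $0$ uniformly as $r\to\infty$ with $M$ fixed. Rotating the outer configuration by $2\pi/3$ preserves its law, as well as $I'$, $\zeta$ and $R_V$. It adds $2\pi/3$ to $\bar\theta_V$. Since $\sum_{k=0}^2e^{4\pi ik/3}=0$, the term containing $S$ contributes nothing to $\E\Delta$. By (\ref{tails}), the third term contributes $O(M^{-2.04})$.

In the first term, run the two explorations on independent configurations, and replace $B$ by $\{I,I'\le n-n_0\}$. This changes the expectation by at most
$$
C\sum_{i+i'>n-n_0}2^{-2.9(i+i')}\,2^{5(i+i'-n)/4}=O(n2^{-2.9n}).
$$
The expectation now factorises. Thus, uniformly in $\tau$ and $g$,
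$$
\E\Delta=\ell(\tau)\,v(g)+O(M^{-2.04})+o(1),
$$
where
$$
\ell(\tau):=\E[\sigma R_J^{5/4}G(\alpha_J);\,I\le n-n_0],\qquad
v(g):=c_0\E[\zeta R_V^{-5/4}G(\theta_V);\,I'\le n-n_0].
$$
The formula for $v$ defines a symmetric measure of mass zero. Any $\nu$ of mass zero equals $\sum_\tau\nu(\tau)(\delta_\tau-\delta_{\tau_0})$, and the norm of a symmetric measure is attained on a rotation-invariant $g$. Extending $\ell$ linearly, we obtain (\ref{linb}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. {\em J. Statist. Phys.} {\bf 63}, 817--835.

\bibitem{ATW} Arnaudon, M., Thalmaier, A. and Wang, F.-Y. (2006). Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. {\em Bull. Sci. Math.} {\bf 130}, 223--233.

\bibitem{BBR} Balister, P., Bollob\'as, B. and Riordan, O. (2014). Essential enhancements revisited. arXiv:1402.0834.

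\bibitem{Bef} Beffara, V. (2008). Is critical 2D percolation universal? In {\em In and Out of Equilibrium 2}, Birkh\"auser, Basel, 31--58.

\bibitem{Cam} Camia, F. (2008). Universality in two-dimensional enhancement percolation. {\em Random Structures Algorithms} {\bf 33}, 377--408.

\bibitem{CN06} Camia, F. and Newman, C. M. (2006). Two-dimensional critical percolation: the full scaling limit. {\em Comm. Math. Phys.} {\bf 268}, 1--38.

\bibitem{CN07} Camia, F. and Newman, C. M. (2007). Critical percolation exploration path and SLE$_6$: a proof of convergence. {\em Probab. Theory Related Fields} {\bf 139}, 473--519.

\bibitem{CNS} Camia, F., Newman, C. M. and Sidoravicius, V. (2004). A particular bit of universality: scaling limits of some dependent percolation models. {\em Comm. Math. Phys.} {\bf 246}, 311--332.

\bibitem{Car} Cardy, J. (2003). Stochastic Loewner evolution and Dyson's circular ensembles. {\em J. Phys. A} {\bf 36}, L379--L386.

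\bibitem{CeL} C\'epa, E. and L\'epingle, D. (2001). Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited. {\em ESAIM Probab. Statist.} {\bf 5}, 203--224.

\bibitem{CL} Chayes, L. and Lei, H. K. (2007). Cardy's formula for certain models of the bond-triangular type. {\em Rev. Math. Phys.} {\bf 19}, 511--565.

\bibitem{DP} Dereudre, D. and Penrose, M. D. (2017). On the critical threshold for continuum AB percolation. arXiv:1712.04737.

\bibitem{DKKMO} Duminil-Copin, H., Kozlowski, K. K., Krachun, D., Manolescu, I. and Oulamara, M. (2020). Rotational invariance in critical planar lattice models. arXiv:2012.11672.

\bibitem{GPS} Garban, C., Pete, G. and Schramm, O. (2013). Pivotal, cluster, and interface measures for critical planar percolation. {\em J. Amer. Math. Soc.} {\bf 26}, 939--1024.

\bibitem{GGM} Giuliani, A., Greenblatt, R. L. and Mastropietro, V. (2012). The scaling limit of the energy correlations in non-integrable Ising models. {\em J. Math. Phys.} {\bf 53}, 095214.

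\bibitem{GS} Goldstein, M. and Schlag, W. (2001). H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. {\em Ann. of Math.} {\bf 154}, 155--203.

\bibitem{GMQ} Gwynne, E., Miller, J. and Qian, W. (2021). Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. {\em Int. Math. Res. Not.} {\bf 2021}, 17971--18036.

\bibitem{HL} Healey, V. O. and Lawler, G. F. (2021). $N$-sided radial Schramm--Loewner evolution. {\em Probab. Theory Related Fields} {\bf 181}, 451--488.

\bibitem{IY} Iyer, S. K. and Yogeshwaran, D. (2012). Percolation and connectivity in AB random geometric graphs. {\em Adv. in Appl. Probab.} {\bf 44}, 21--41.

\bibitem{Kes} Kesten, H. (1987). Scaling relations for 2D-percolation. {\em Comm. Math. Phys.} {\bf 109}, 109--156.

\bibitem{LPS} Langlands, R., Pouliot, P. and Saint-Aubin, Y. (1994). Conformal invariance in two-dimensional percolation. {\em Bull. Amer. Math. Soc.} {\bf 30}, 1--61.

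\bibitem{LSW01} Lawler, G. F., Schramm, O. and Werner, W. (2001). Values of Brownian intersection exponents II: plane exponents. {\em Acta Math.} {\bf 187}, 275--308.

\bibitem{LSW02} Lawler, G. F., Schramm, O. and Werner, W. (2002). One-arm exponent for critical 2D percolation. {\em Electron. J. Probab.} {\bf 7}, no. 2.

\bibitem{MMS} Menshikov, M. V., Molchanov, S. A. and Sidorenko, A. F. (1988). Percolation theory and some applications. {\em J. Soviet Math.} {\bf 42}, 1766--1810.

\bibitem{Nol} Nolin, P. (2008). Near-critical percolation in two dimensions. {\em Electron. J. Probab.} {\bf 13}, 1562--1623.

\bibitem{OA} OpenAI (2026). Cardy's formula for critical Poisson--Voronoi percolation. Preprint, github.com/openai/math.

\bibitem{SS} Schramm, O. and Smirnov, S. (2011). On the scaling limits of planar percolation. {\em Ann. Probab.} {\bf 39}, 1768--1814.

\bibitem{Smi} Smirnov, S. (2001). Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. {\em C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 333}, 239--244.

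\bibitem{SW} Smirnov, S. and Werner, W. (2001). Critical exponents for two-dimensional percolation. {\em Math. Res. Lett.} {\bf 8}, 729--744.

\end{thebibliography}
\end{document}
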